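\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{teor}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\newcommand{\Alt}{\mathrm{A}}
\newcommand{\Sym}{\mathrm{S}}

\begin{document}

\title{Finite groups with few orbits of each size or order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Landau, the order of a finite group is bounded in terms of the number of its conjugacy classes. In this paper it is proved that the order is already bounded in terms of the largest number of classes of the same size, and even in terms of the largest number of classes that share both their size and the order of their elements. This settles a conjecture previously known for solvable groups and for simple groups. A counterpart for automorphism orbits is also proved: if the elements of each order in a finite group $G$ form at most $m$ orbits under $\Aut(G)$, then $G$ has a characteristic subgroup of index bounded in terms of $m$ whose second derived subgroup is nilpotent. This generalizes results of Kohl, of Dantas, Garonzi and Bastos, and of Bors, Giudici and Praeger.
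\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$ let $k(G)$ be the number of conjugacy classes of $G$ and let $\omega(G)$ be the number of its ``automorphism orbits'', the orbits of $\Aut(G)$ on $G$. Landau \cite{landau} proved that $|G|$ is bounded in terms of $k(G)$. Elementary abelian groups show that $|G|$ is not bounded in terms of $\omega(G)$. Such a bound does hold for non-abelian simple groups, by Kohl \cite{kohl}, and more generally for groups with trivial solvable radical, by Dantas, Garonzi and Bastos \cite[Theorem 2]{dgb}. In this paper we put no restriction on the total number of classes or orbits. We only limit how many of them may have the same size, or consist of elements of the same order.

\ 

For conjugacy classes the question goes back to Markel \cite{markel}, who conjectured that $\Sym_3$ is the only non-trivial finite group whose classes have pairwise distinct sizes. A proof is given in a recent preprint of Damele \cite{damele}. More generally it has been conjectured (see \cite{nguyen}) that for every $m$ only finitely many finite groups have at most $m$ classes of each size. Jaikin-Zapirain \cite{jaikin} proved this for solvable groups. Nguyen \cite{nguyen} proved it for simple groups, and for groups all of whose quotients satisfy the hypothesis. The analogous statement for character degrees is a theorem of Moret\'o \cite{moreto} and Craven \cite{craven}. The hypothesis on degrees passes to quotients, and the difficulty with class sizes is that there is no such reduction. In Section \ref{classes} we prove the conjecture. In fact it is enough to bound the number of classes having a given size \emph{and} a given element order.

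\ 

The proof compares two estimates for the average of $|C_G(x)|^{\theta}$, with $0<\theta<1$. An alternating composition factor of large degree $a$ makes this average large. The hypothesis makes it small, provided that the prime divisors of $|G|$ are not too large, and we show that they are polynomially bounded in $a$. Rationality and small centralizers were already used in \cite{jaikin}. For $m=1$, Damele \cite{damele} uses logarithmic moments and alternating chief factors in a similar spirit, together with the known composition factors of rational groups.

\ 

For automorphism orbits the starting point is Zhang's work \cite{zhang} on the groups in which the elements of each order form a single orbit. Write $e(G)$ for the number of element orders of $G$ and $R$ for the solvable radical. Bors, Giudici and Praeger \cite{bgp} bounded $|G:R|$ in terms of $\omega(G)-e(G)$, and also in terms of the two numbers $\omega(G)/e(G)$ and $e(R)$. In Section \ref{orbits} we assume only that the elements of each order form at most $m$ orbits, which is weaker than either of their hypotheses. We show that $G$ then has a characteristic subgroup $H$ of bounded index with $H''$ nilpotent. If $\omega(G)$ itself is bounded, $H'$ can be taken nilpotent. Whether $\omega(G)/e(G)$ alone bounds $|G:R|$ is not decided here. In Section \ref{examples} two families of examples mark the limits of these results.

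\ 

All groups are finite, and both main theorems depend on the classification of the finite simple groups. A quantity is called \emph{$m$-bounded} if it is bounded above by a function of $m$. We write $o(x)$ for the order of $x$, and $F(G)$, $E(G)$, $F^*(G)$ for the Fitting subgroup, the layer and the generalized Fitting subgroup. Logarithms are natural unless a base is shown.

\section{Groups with few conjugacy classes of each size} \label{classes}

Let $\mu(G)$ be the largest number of conjugacy classes of $G$ that have the same size and consist of elements of the same order.

\begin{teor} \label{main}
For every positive integer $m$ there are only finitely many finite groups $G$ with $\mu(G)\leq m$. In particular, the order of a finite group is bounded in terms of the largest number of its conjugacy classes of the same size.
\end{teor}

We begin with three lemmas on rationality. Let $\Inn(G)\leq A\leq\Aut(G)$. We say that $G$ is \emph{$m$-semirational with respect to $A$} if the generators of each cyclic subgroup of $G$ lie in at most $m$ orbits of $A$. When $A=\Inn(G)$ we omit it. The property passes to every $A$-invariant section $K/N$, with the induced automorphisms, because each generator of $\langle xN\rangle$ is the image of a generator of $\langle x\rangle$. The generators of $\langle x\rangle$ have the same order and the same centralizer, so a group with $\mu(G)\leq m$ is $m$-semirational.

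\ 

Put $M=m!$. If $G$ is $m$-semirational and $x\in G$, the units $j$ modulo $o(x)$ for which $x^j$ is conjugate to $x$ form a subgroup of index at most $m$. Hence
\begin{equation} \label{power}
x \text{ is conjugate to } x^{j^M} \text{ for every integer } j \text{ coprime to } |G|.
\end{equation}
Let $\rho(n)$ be the number of $M$-th powers in the group of units modulo $n$. The function $\rho$ is multiplicative, and $\rho(n)\geq n/(4M)$ if $n$ is a prime power. So $\rho(n)\geq\sqrt n$ for all prime powers $n\geq(4M)^2$, and there is $\delta>0$, depending only on $m$, such that
\begin{equation} \label{rho}
\rho(n)\geq\delta\sqrt n\quad\text{for all } n\geq1.
\end{equation}

Results like the next one are well known (see \cite{fs}, \cite{trefethen}). We include a short proof of the form we need.

\begin{lemma} \label{lie}
If $G$ is $m$-semirational with respect to $A$, then the composition factors of $G$ of Lie type have $m$-bounded order.
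\end{lemma}

\begin{proof}
Let $S$ be such a factor. Then $G$ has an $A$-invariant section $S^t$. If $(s,1,\ldots,1)$ and $(s^j,1,\ldots,1)$ lie in the same $A$-orbit then $s$ and $s^j$ lie in the same $\Aut(S)$-orbit. So $S$ is $m$-semirational with respect to $\Aut(S)$.

Let $S$ be defined over the field with $q=p^f$ elements, and let $\ell$ be the rank of the corresponding adjoint algebraic group. Its Lie algebra $\mathfrak g$ has dimension $D\leq4\ell^2$. The group $I$ of inner-diagonal automorphisms of $S$ acts faithfully on $\mathfrak g$, and $|\Aut(S):I|\leq6f$. Suppose that a semisimple element $s\in S$ has an eigenvalue of order $n$ on $\mathfrak g$. Every primitive $n$-th root of unity is then an eigenvalue of some generator of $\langle s\rangle$, and these generators lie in at most $6fm$ classes of $I$. Therefore
\begin{equation} \label{phi}
\varphi(n)\leq6fmD,
\end{equation}
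where $\varphi$ is Euler's function.

If $\ell\geq9$ then $S$ is classical, and a Levi subgroup of $S$ contains a central quotient of $\SL(h,q)$ with $h=\lfloor\ell/3\rfloor$. The group $\SL(h,q)$ has an element with eigenvalues $\zeta,\zeta^q,\ldots,\zeta^{q^{h-1}}$, where $\zeta$ has order $(q^h-1)/(q-1)$. On $\mathfrak g$ this element has the eigenvalue $\zeta^{q-1}$, of order at least $q^{h-1}/h$. So (\ref{phi}) implies that $\ell$ is $m$-bounded, and hence so is $D$. Finally, $S$ has a semisimple element of order at least $(q-1)/2$. One of its eigenvalues on $\mathfrak g$ has order at least $((q-1)/2)^{1/D}$, so (\ref{phi}) implies that $q$ is $m$-bounded.
\end{proof}

The second lemma is a variant of the classical bounds of Minkowski and Schur.

\begin{lemma} \label{schur}
There is a number $c_1$, depending only on $m$, with the following property. Let $H$ be an $m$-semirational group with a faithful complex character of degree $d$. Then $\log|L|\leq c_1d$ for every solvable subgroup $L$ of $H$, and $\log|L|\leq c_1d(\log r)/r$ if $L$ is an $r$-subgroup for a prime $r$.
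\end{lemma}

\begin{proof}
Let $\chi$ be the character and let $B$ be an abelian subgroup of $H$. By (\ref{power}), the linear constituents of $\chi_B$ are permuted by the maps $\lambda\mapsto\lambda^{j^M}$ with $j$ coprime to $|H|$. The orbit of a constituent of order $n$ has length $\rho(n)$, and all its members have the same kernel. Let $n_1,\ldots,n_s$ be the orders of representatives of the orbits. Since $\chi$ is faithful,
$$\log|B|\leq\sum_i\log n_i,\qquad\text{and}\qquad\sum_i\rho(n_i)\leq d.$$
By (\ref{rho}) we have $\log n_i\leq\rho(n_i)/\delta$, so $\log|B|\leq d/\delta$. If $B$ is an $r$-group then $n_i$ is a power of $r$, so
$$\log n_i\leq4M\rho(n_i)\frac{\log n_i}{n_i}\leq4M\rho(n_i)\frac{\log r}{r},$$
and $\log|B|\leq4Md(\log r)/r$.

By a theorem of Dornhoff \cite{dornhoff}, a finite solvable subgroup of $\GL(d,\mathbb C)$ has an abelian subgroup of index at most $9^d$. A finite $r$-subgroup of $\GL(d,\mathbb C)$ is monomial, so it has an abelian subgroup whose index divides the $r$-part of $d!$, which is at most $r^{d/(r-1)}$. Both assertions follow.
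\end{proof}

The covering by eigenspaces in the next proof comes from the theory of groups with small fields of character values (see \cite{soares}, \cite{thompson}).

\begin{lemma} \label{primes}
There is a number $c_2\geq1$, depending only on $m$, with the following property. Let $a\geq5$ and let $G$ be an $m$-semirational group with no alternating composition factor of degree larger than $a$. Then every prime divisor of $|G|$ is at most $a^{c_2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lie} and the classification there is an $m$-bounded number $c$ such that every prime dividing the order of a non-abelian composition factor of $G$ is at most $b=\max\{a,c\}$. Let $p>b$ be a prime divisor of $|G|$. Passing to a quotient, we may assume that $p$ does not divide the order of any proper quotient of $G$. Let $V$ be a minimal normal subgroup of $G$. Then $p$ divides $|V|$, so $V$ is elementary abelian, say of order $p^d$. The group $H=G/C_G(V)$ is an $m$-semirational $p'$-group. In particular the Brauer character of $V$ is a faithful complex character of $H$ of degree $d$.

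Choose a primitive root $g$ modulo $p$ that is coprime to $|G|$, and let $\lambda\in\mathbb F_p$ be the image of $g^M$. Its multiplicative order $n$ is at least $(p-1)/M$. If $\rho(n)=1$ then $p$ is $m$-bounded by (\ref{rho}), so assume $\rho(n)\geq2$. By (\ref{power}), for every $v\in V$ there is $h\in H$ sending $v$ to $\lambda v$. On the other hand, suppose that $\lambda$ is an eigenvalue of $h\in H$. Then $n$ divides $|G|$, and (\ref{power}) applied to $h$ shows that the $\rho(n)$ scalars $\lambda^{j^M}$ are eigenvalues of $h$ with equal multiplicities. So the $\lambda$-eigenspace of $h$ has dimension at most $d/2$. These eigenspaces cover $V$, hence
$$|H|\geq p^{d/2}.$$

Let $\pi$ be the set of primes larger than $b$. Every composition factor of $H$ is a $\pi'$-group or has prime order. So $H$ has a Hall $\pi$-subgroup \cite[Theorem 6.3.5]{gorenstein}, and this subgroup is solvable. We apply Lemma \ref{schur} to it and to the Sylow $r$-subgroups with $r\leq b$, and obtain
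$$\frac d2\log p\leq\log|H|\leq c_1d\Big(1+\sum_{r\leq b}\frac{\log r}{r}\Big),$$
where $r$ runs over the primes. By Mertens' estimate the last sum is $\log b+O(1)$. The lemma follows.
\end{proof}

For a group $X$ and a real number $0<\theta<1$ put
$$k_\theta(X)=\frac1{|X|}\sum_{x\in X}|C_X(x)|^\theta.$$
The same formula with $\theta=1$ gives $k(X)$. Centralizer orders do not increase on passing to a subgroup $Y$ or to a quotient $X/N$. Therefore
\begin{equation} \label{moments}
k_\theta(X/N)\leq k_\theta(X),\quad k_\theta(Y)\leq|X:Y|\,k_\theta(X),\quad k(X)\leq|X|^{1-\theta}k_\theta(X).
\end{equation}

We can now prove Theorem \ref{main}. Fix a group $G$ with $\mu(G)\leq m$.

\subsection{} \label{euler} If $0<\theta<1$ then $k_\theta(G)\leq m\prod_r(1-r^{\theta-1})^{-2}$, where $r$ runs over the prime divisors of $|G|$.

\ 

A class whose centralizers have order $n$ contributes $n^{\theta-1}$ to $k_\theta(G)$. Its size is $|G|/n$ and the order of its elements divides $n$. So there are at most $m\tau(n)$ such classes, where $\tau(n)$ is the number of divisors of $n$. Thus $k_\theta(G)\leq m\sum_n\tau(n)n^{\theta-1}$, the sum being over the divisors of $|G|$. This sum is at most the stated Euler product. \hfill $\qed$

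\subsection{} \label{bounded} The prime divisors of $|G|$ are $m$-bounded.

\ 

By Lemma \ref{primes} it is enough to bound the largest degree $a$ of an alternating composition factor of $G$. We may assume that $a$ exceeds any given absolute constant. Put $z=\exp((\log a)^2/3)$. By a theorem of Erd\H os and Tur\'an \cite{et}, the proportion of elements of $\Sym_a$ of order less than $z$ tends to $0$ as $a\to\infty$. So at least half of the elements of each coset of $\Alt_a$ in $\Sym_a$ have order at least $z$.

Let $K/N\cong\Alt_a^t$ be a chief factor of $G$. An element $x\in G$ induces on it an element $(x_1,\ldots,x_t)\sigma$ of $\Sym_a\wr\Sym_t$. Let $l$ be the length of the cycle of $\sigma$ containing $1$. Then $x^l$ induces on the first direct factor the element $w(x)\in\Sym_a$ obtained by multiplying the $x_i$ along this cycle, and $o(w(x))$ divides $o(x)$. As $x$ runs over a coset of $K$, the permutation $\sigma$ is constant and $w(x)$ is uniformly distributed over a coset of $\Alt_a$. Hence at least half of the elements $x\in G$ satisfy $|C_G(x)|\geq o(x)\geq z$.

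By Lemma \ref{primes} the prime divisors of $|G|$ are at most $y=a^{c_2}$. As in Rankin's method for counting integers without large prime factors, we choose $\theta=1/\log y$, which is at most $1/2$. The previous paragraph gives
$$k_\theta(G)\geq\tfrac12z^\theta=\tfrac12a^{1/(3c_2)}.$$
For a prime $r\leq y$ we have $r^{\theta-1}\leq\min\{3/r,\,2^{-1/2}\}$. Since $\sum_{r\leq y}1/r=\log\log y+O(1)$, it follows from \ref{euler} that $k_\theta(G)\leq m(\log y)^C$ for an absolute constant $C$. Thus
$$a^{1/(3c_2)}\leq2m(c_2\log a)^C,$$
and $a$ is $m$-bounded. \hfill $\qed$

\ 

By a theorem of Keller \cite[Theorem B]{keller}, there is an absolute constant $0<\beta\leq1$ such that $k(X)\geq|X|^\beta$ for every solvable group $X$ with trivial Frattini subgroup. From now on let $\theta=1-\beta/2$. By \ref{euler} and \ref{bounded}, $k_\theta(G)$ is $m$-bounded.

\subsection{} \label{nilp} Let $R$ be the solvable radical of $G$. Then $|G:\Phi(R)|$ is $m$-bounded.

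\ 

Some $x\in G$ satisfies $|C_G(x)|^\theta\leq k_\theta(G)$. Hartley's generalization of the Brauer--Fowler theorem \cite{hartley} states that the index of the solvable radical of a finite group is bounded in terms of the order of the centralizer of any one element. So $|G:R|$ is $m$-bounded. Let $X=R/\Phi(R)$. By Keller's theorem and (\ref{moments}),
$$|X|^\beta\leq k(X)\leq|X|^{\beta/2}k_\theta(X)\leq|X|^{\beta/2}\,|G:R|\,k_\theta(G).$$
Hence $|X|$ is $m$-bounded. \hfill $\qed$

\subsection{} \label{sylow} For every prime $p$, the Sylow $p$-subgroup $P$ of $\Phi(R)$ has $m$-bounded order.

\ 

We use two ideas found in \cite{jaikin2}: counting Jordan blocks, and the large average element order in a powerful group. We may assume $P\neq\{1\}$, so $p$ is $m$-bounded. Since $\Phi(R)$ is nilpotent, $P$ is a quotient of it. By \ref{nilp} and (\ref{moments}), $k_\theta(P)$ is $m$-bounded. Choose $x\in P$ with $|C_P(x)|$ $m$-bounded. If $N\unlhd P$ and $W=N/\Phi(N)$, then $(x-1)^{o(x)}=0$ on $W$, so
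$$|W|\leq|C_W(x)|^{o(x)}\leq|C_P(x)|^{|C_P(x)|}.$$
Thus there is an $m$-bounded $d$ such that every normal subgroup of $P$ is generated by $d$ elements.

Let $T$ be the intersection of the kernels of all homomorphisms $P\to\GL(d,\mathbb F_p)$. Put $Q=T$ if $p$ is odd and $Q=\Phi(T)$ if $p=2$. Then $|P:Q|$ is $m$-bounded, and $Q$ is powerful by \cite[Proposition 2.12]{ddms}. We may assume that $Q$ has exponent $p^s>1$. By \cite[Theorem 2.7]{ddms} we have $|Q|\leq p^{ds}$, and $g\mapsto g^{p^{s-1}}$ is a non-trivial homomorphism on $Q$. So at least half of the elements of $Q$ have order $p^s$, and
$$\tfrac12p^{s\theta}\leq k_\theta(Q)\leq|P:Q|\,k_\theta(P).$$
Therefore $s$ is $m$-bounded, and so is $|P|$. \hfill $\qed$

\ 

By \ref{bounded}, \ref{nilp} and \ref{sylow} the order of $G$ is $m$-bounded. This proves Theorem \ref{main}.

\section{Groups with few automorphism orbits of each order} \label{orbits}

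For automorphism orbits the order of the group cannot be bounded, and we obtain a structure theorem instead.

\begin{teor} \label{aut}
Let $G$ be a finite group in which the elements of each order form at most $m$ automorphism orbits. Then $G$ has a characteristic subgroup $H$ of $m$-bounded index such that $H''$ is nilpotent. In particular the solvable radical of $G$ has $m$-bounded index. If $\omega(G)\leq m$ then $H$ can be chosen so that $H'$ is nilpotent.
\end{teor}

Once more we cannot pass to quotients, because elements of equal order in a quotient may lift to elements of different orders. We will work inside characteristic subgroups of small exponent, and for this we need a lemma on linear groups. The last part of its proof follows the usual analysis of primitive linear groups, which goes back to Suprunenko.

\begin{lemma} \label{primitive}
Let $W$ be a finite vector space over $\mathbb F_p$ and let $Y\leq\GL(W)$ be irreducible and primitive, with at most $n$ orbits on $W$. Let $X$ be a normal subgroup of $Y$ whose composition factors of Lie type have order at most $n$. Then either $X$ has a cyclic subgroup $Z\unlhd Y$ with $C_X(Z)=Z$, or both $p$ and $|X|$ are $n$-bounded.
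\end{lemma}

\begin{proof}
Let $N$ be any non-abelian normal subgroup of $Y$. By primitivity $W$ is a direct sum of copies of one faithful irreducible $\mathbb F_pN$-module $U$. The algebra spanned by $N$ in $\operatorname{End}(W)$ is therefore $\mathrm M_u(F)$, where $F=\operatorname{End}_N(U)$ is a finite field and $u=\dim_FU\geq2$. Its maximal left ideals are the annihilators of the lines of the $F$-space $U$. So there are more than $|F|^{u-1}$ of them, and each is the annihilator of a vector of $W$. Hence $Y$, acting by conjugation, has at most $n$ orbits on them. Since $C_Y(N)$ fixes them all,
\begin{equation} \label{lines}
|F|^{u-1}\leq n\,|Y:C_Y(N)|.
\end{equation}

We claim that the components of $X$ have $n$-bounded order. It is enough to consider a component $L$ with $L/Z(L)\cong\Alt_a$, where $a$ is large in terms of $n$. By James \cite{james} and Wagner \cite{wagner}, for large $a$ the only non-trivial irreducible projective representation of $\Alt_a$ of degree less than $a^{3/2}$, in any characteristic, is the fully deleted permutation module, of degree $a-1$ or $a-2$. Let $N$ be the product of the $Y$-conjugates of $L$ and let $j$ be their number. Then $u\geq(a-2)^j$ and $|Y:C_Y(N)|\leq j!\,(a!)^j$. So (\ref{lines}) forces $j=1$ and $u<a^{3/2}$. Thus $N\cong\Alt_a$, the module $U$ is the fully deleted permutation module, and $Y$ permutes the lines of $U$ through $\Aut(N)=\Sym_a$. Denoting by $v_1,\ldots,v_a$ the standard basis of the permutation module, consider the images in $U$ of
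$$v_1-v_2+\cdots+v_{2i-1}-v_{2i},\qquad 1\leq i<a/4.$$
The most frequent coordinate of this vector occurs $a-2i$ times. That number is unchanged by permuting the coordinates, multiplying by a non-zero scalar or adding a constant vector. So the corresponding lines lie in distinct orbits, and $a/4-1\leq n$. The claim is proved.

Let $Z$ be maximal among the abelian subgroups of $X$ that are normal in $Y$. It is cyclic, by primitivity. Put $X_0=C_X(Z)$ and $N=F^*(X_0)$. By maximality $Z(N)=Z$, and so $C_{X_0}(N)=Z$. If $N$ is abelian then $X_0=Z$, which is the first alternative.

Suppose that $N$ is non-abelian, and define $F$ and $u$ as above. Every characteristic abelian subgroup of $Q=F(X_0)$ lies in $Z$. By P. Hall's theorem \cite[Theorem 5.4.9]{gorenstein}, $Q$ is a central product of $Z$ and extraspecial groups. Since $U$ is faithful, $|Q:Z|\leq u^2$ and $N$ has at most $\log_2u$ components. We now count the automorphisms that $Y$ induces on $N$. It acts on $Z\leq F^\times$ through automorphisms of $F$, of which there are at most $\log_2|F|$. An automorphism of $Q$ that is trivial on $Z$ is determined by the images of at most $2\log_2u$ elements of prime order modulo $Z$, and there are at most $u^3$ choices for each image. The components have $n$-bounded order. So (\ref{lines}) gives
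$$|F|^{u-1}\leq n\log_2|F|\cdot2^{c(\log_2u)^2}$$
with $c$ $n$-bounded. As $u\geq2$, both $u$ and $|F|$ are $n$-bounded, and hence so are $p$ and $|N|$. Finally $X_0/Z$ embeds in $\Aut(N)$ and $X/X_0$ embeds in $\Aut(Z)$.
\end{proof}

We turn to the proof of Theorem \ref{aut}. Put $A=\Aut(G)$. The group $G$ is $m$-semirational with respect to $A$, so by Lemma \ref{lie} its composition factors of Lie type have $m$-bounded order.

\subsection{} \label{layer} The layer $E=E(G)$ has $m$-bounded order.

\ 

Write $E/Z(E)=S_1\times\cdots\times S_t$. Each $S_i$ is alternating or has $m$-bounded order, so its Schur multiplier has $m$-bounded order. Hence $Z(E)$ has $m$-bounded exponent, and the involutions of $E/Z(E)$ lift to elements of $m$-bounded order. It follows that the number of $A$-orbits on these involutions is $m$-bounded. This number is at least $t$, because $A$ preserves the number of non-trivial coordinates. If $S_i\cong\Alt_a$ with $a\geq7$, it is also at least $\lfloor a/4\rfloor$, the number of cycle types of involutions in $\Alt_a$. So $t$ and all the $|S_i|$ are $m$-bounded. \hfill $\qed$

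\ 

For each prime $p$, the group $O_p(G)$ has a characteristic subgroup $D_p$ on which every non-trivial $p'$-automorphism of $O_p(G)$ acts non-trivially, and whose exponent divides $p$ if $p$ is odd and divides $4$ if $p=2$. For odd $p$ this is \cite[Theorem 5.3.13]{gorenstein}. For $p=2$ take a critical subgroup $C$ as in \cite[Theorem 5.3.11]{gorenstein}. Since $C/Z(C)$ is elementary abelian, $x\mapsto x^4$ is an endomorphism of $C$, and its kernel has the required property by \cite[Satz IV.5.12]{huppert}.

Let $\mathcal V_p$ be the set of factors of an $A$-composition series of $D_p$, and let $\mathcal V$ be the union of the $\mathcal V_p$. The group $A$ has at most $3m$ orbits on $D_p$. So $|\mathcal V_p|\leq3m$, and $A$ has at most $3m$ orbits on each $V\in\mathcal V$.

\subsection{} \label{kernel} The subgroup $K=C_G(E)\cap\bigcap_{V\in\mathcal V}C_G(V)$ is nilpotent.

\ 

A $p'$-element of $K$ centralizes $D_p$ by coprime action, and hence centralizes $O_p(G)$. So $K$ induces a $p$-group on $O_p(G)$ for every $p$. It follows that $K/C_K(F(G))$ is nilpotent and that $K\cap F(G)$ lies in the hypercenter of $K$. Since $C_K(F(G))\leq C_G(F^*(G))\leq F(G)$, the group $K$ is nilpotent. \hfill $\qed$

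\subsection{} \label{local} For each $V\in\mathcal V$ there is a characteristic subgroup $H_V$ of $G$ of $m$-bounded index with $H_V''\leq C_G(V)$. We can take $H_V=G$ for all but an $m$-bounded number of $V$.

\ 

Let $V\in\mathcal V_p$. Write $V=W_1\oplus\cdots\oplus W_t$, where $A$ permutes the $W_i$ transitively and the stabilizer of $W_1$ induces on it an irreducible primitive group $Y$. The number of non-zero coordinates of a vector is $A$-invariant, so $t\leq3m$. An element of $A$ that maps a non-zero vector of $W_1$ into $W_1$ stabilizes $W_1$, so $Y$ has at most $3m$ orbits on $W_1$.

Let $G_V$ be the subgroup of $G$ stabilizing every $W_i$. It is characteristic, of index at most $t!$. It induces on $W_1$ a normal subgroup $X$ of $Y$, and $G_V/C_G(V)$ embeds in $X^t$. We apply Lemma \ref{primitive}. In the first alternative $X$ is metabelian, and we put $H_V=G_V$. Otherwise $p$ and $|X|$ are $m$-bounded, and we put $H_V=C_G(V)$.

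If $H_V\neq G$ then either $p$ is $m$-bounded or $t\geq2$. If $t\geq2$ and $p$ is odd, then $D_p$ contains at least two $A$-orbits of elements of order $p$. If this happens for distinct primes $p_1,\ldots,p_s$, then the elements of order $p_1\cdots p_s$ in $D_{p_1}\times\cdots\times D_{p_s}$ form at least $2^s$ orbits, so $2^s\leq m$. Thus $H_V\neq G$ occurs only for an $m$-bounded number of primes, and for at most $3m$ factors $V$ for each of them. \hfill $\qed$

\ 

Let $H=C_G(E)\cap\bigcap_{V\in\mathcal V}H_V$. By \ref{layer} and \ref{local} this is a characteristic subgroup of $m$-bounded index. We have $H''\leq K$, so $H''$ is nilpotent by \ref{kernel}.

Suppose finally that $\omega(G)\leq m$. Then $|\mathcal V|\leq m$. Consider a factor $V$ for which the first alternative of Lemma \ref{primitive} holds. Since $\Aut(Z)$ is abelian, $[X,Y]\leq C_X(Z)=Z$. So the stabilizer of $W_1$ in $A$ acts trivially on the quotient $X/Z$ of $G_V$. This stabilizer has index $t$ in $A$, and hence has at most $tm$ orbits on $G$. Therefore $|X:Z|\leq tm$. Replace $H_V$ by the intersection of the $t$ images under $A$ of the preimage of $Z$ in $G_V$. The new subgroup is characteristic, has $m$-bounded index and induces an abelian group on $V$. With these choices $H'\leq K$. This proves Theorem \ref{aut}.

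\section{Two infinite families of examples} \label{examples}

Theorem \ref{main} suggests weakening the hypothesis of Theorem \ref{aut}, by counting only the automorphism orbits that agree in both element order and class size. The first family below shows that this is not possible. The second, which appears in the work of Laffey and MacHale \cite{lm}, shows that in Theorem \ref{aut} the subgroup $H$ itself cannot be required to be nilpotent.

\begin{teor} \label{ex}
For every positive integer $t$, two elements of $\Alt_5^t$ whose conjugacy classes have the same size lie in the same automorphism orbit. For every odd prime $r$ there is a group $G$ with $\omega(G)=3$ all of whose nilpotent subgroups have index at least $r$.
\end{teor}

\begin{proof}
We have $\Aut(\Alt_5^t)=\Sym_5\wr\Sym_t$. So the orbit of an element is determined by the numbers $n_1,n_2,n_3,n_5$ of its coordinates of order $1,2,3,5$. Its centralizer has order
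$$60^{n_1}4^{n_2}3^{n_3}5^{n_5}=4^{n_1+n_2}\,3^{n_1+n_3}\,5^{n_1+n_5}.$$
The three exponents on the right have sum $t+2n_1$. Hence they determine $n_1$, and then $n_2$, $n_3$ and $n_5$.

For the second assertion, use Dirichlet's theorem to choose a prime $p$ that is a primitive root modulo $r$. Let $F$ be the field with $p^{r-1}$ elements, let $C\leq F^\times$ have order $r$, and let $G$ be the Frobenius group $C\ltimes F$. Its nilpotent subgroups lie in $F$ or have order $r$, so they have index at least $r$. The group $G$ is normal in the group of all semilinear affine permutations of $F$. Multiplications are transitive on $F-\{0\}$, each non-trivial coset of $F$ in $G$ is a conjugacy class, and the powers of $x\mapsto x^p$ permute these cosets transitively. Therefore $\omega(G)=3$.
\end{proof}

\end{document}
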